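# Ricci flow through singularities is not unique in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit metric on the closed manifold $S^1\times S^3/Q_8$ whose Ricci flow pinches one neck and then has two smooth continuations. One lives on $S^4$, the other on an $S^2$-bundle over $\mathbb{RP}^2$. Consequently, in every dimension $n\ge4$ there are closed Ricci flows with arbitrarily many pairwise non-homeomorphic smooth continuations. If orbifold points are allowed, one closed initial metric has uncountably many evolutions.

## 1. Introduction

### Previous results

In dimension three, Ricci flow through singularities exists (Kleiner–Lott [KL]) and is unique (Bamler–Kleiner [BK]).

Angenent and Knopf [AK2] showed that uniqueness fails from dimension five on. For $5\le n\le9$ and any $m$, they found a noncompact shrinking soliton whose limit cone can be continued by at least $m$ expanding solitons on each of $S^p\times\mathbb R^{q+1}$ and $\mathbb R^{p+1}\times S^q$, where $p,q\ge2$ and $p+q=n-1$. Stolarski [S] realized these shrinkers as singularity models of closed flows, as a first step toward nonuniqueness on closed manifolds. Deruelle, Ozuch and Schulze [DOS] constructed families of flows out of the cone of any unstable expander, including a four-dimensional example. There the initial datum is the singular cone itself.

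For smooth initial data, dimension four was left open in [AK2], and Kim and Ozuch [KO] list it as open in November 2026. Haslhofer [H, Conjecture 1.9] proposed a mechanism. A neck $\mathbb R\times S^3/\mathbb Z_k$, $k\ge3$, should admit both an orbifold cap and a smooth cap modelled on Appleton's steady soliton [A1].

### New results

Let $(N,g(t))$, $0\le t<T$, be a Ricci flow. Let $N^{\rm reg}$ be the set of points near which the curvature stays bounded, and let $g(T)$ be the limit metric there.

A **smooth continuation** is a complete Ricci flow $(M,\hat g(t))$, $T<t\le T+\tau$, with an open embedding $\iota:N^{\rm reg}\to M$ that is bijective on connected components. We require that, as $t\searrow T$:

* $\iota^*\hat g(t)\to g(T)$ in $C^\infty_{\rm loc}$;
* each component of $(M,\hat g(t))$ converges in the Gromov–Hausdorff sense to the metric completion of the corresponding component of $(N^{\rm reg},g(T))$.

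The two flows then glue along $N^{\rm reg}$ to a Ricci flow spacetime in the sense of [KL, AK2].

Let $Q_8=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}\subset S^3$, and let $g_\Sigma$ be the metric of curvature one on $\Sigma=S^3/Q_8$.

**Theorem 1.** *The Ricci flow on $N=(\mathbb R/2\pi\mathbb Z)\times\Sigma$ starting from*
$$g(0)=4\,dx^2+(2-\cos x)^2g_\Sigma$$
*develops a Type I singularity at a time $T\le\frac12$. The singular set is $\{0\}\times\Sigma$, which shrinks to a point. The flow has a smooth continuation on $S^4$, and another on an $S^2$-bundle $Y$ over $\mathbb{RP}^2$. Both have positive scalar curvature.*

**Corollary 2.** *Let $n\ge4$.*

1. *For every $m$ there is a closed connected Riemannian $n$-manifold whose Ricci flow has, at its first singular time, at least $m$ smooth continuations on pairwise non-homeomorphic closed manifolds.*
2. *There is a complete $n$-manifold of bounded curvature whose Ricci flow has continuum many smooth continuations with pairwise non-isometric spacetimes.*

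**Theorem 3.** *The flow of Theorem 1 also continues as an orbifold Ricci flow on $S^4/Q_8$, with two orbifold points, for $T<t\le T+\tau$. For every $T'\in(T,T+\tau)$ one may follow this flow until time $T'$ and then continue smoothly on $S^4$. In this way $g(0)$ has uncountably many pairwise non-isometric evolutions on a common time interval, all with nonnegative scalar curvature.*

These results improve the nonuniqueness theorem of [AK2] in three ways:

* They hold in dimension four, the lowest dimension one can expect in view of [BK].
* They hold on closed manifolds.
* They give arbitrarily many topological types, and uncountably many evolutions of one metric.

Our flows are not solitons, and we do not determine their blow-up limits as $t\searrow T$.

The main step is an existence theorem. Call $g_0=dx^2+\psi(x)^2g_\Sigma$ on $M^\circ=(0,\ell)\times\Sigma$, $\ell<\infty$, **admissible** if $\psi$ is smooth and positive, and for some $\epsilon>0$
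$$|\psi'|\le1,\qquad \psi\to0\text{ at both ends},\qquad |\psi'|\ge\epsilon\psi^4\text{ near both ends}.$$

**Theorem 4.** *Let $g_0$ be admissible, and let $M$ be either $S^4$ or $Y$. There are a smooth Ricci flow $g(t)$, $0<t\le\tau$, on $M$ and an open embedding $\iota:M^\circ\to M$ such that, as $t\searrow0$, $\iota^*g(t)\to g_0$ in $C^\infty_{\rm loc}$ and $(M,g(t))$ converges in the Gromov–Hausdorff sense to the completion of $(M^\circ,g_0)$. Moreover $R_{g(t)}\ge\inf R_{g_0}$.*

### Method and tools

The group $Q_8$ has three subgroups $\mathbb Z_4$, so $\Sigma$ can be filled by a disc bundle over $\mathbb{RP}^2$ in three ways. Equal fillings at the two ends give $Y$, and different fillings give $S^4$. We insert fillings of size $r$, prove estimates independent of $r$, and let $r\to0$.

The idea of using quotient necks is Haslhofer's. The approximation scheme follows Angenent–Caputo–Knopf [ACK]. Our scale-invariant inequalities are inspired by Appleton's for $U(2)$-invariant flows [A2]. The flow on $S^4$ does not have $U(2)$ symmetry, even locally, and Section 5 controls the deviation from it.

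Besides Hamilton's compactness theorem and Shi's estimates (see [MT]), we use two standard results.

**(T1) Pseudolocality** ([P, Theorem 10.3], [L]). Suppose a closed Ricci flow initially has $|\mathrm{Rm}|\le\rho^{-2}$ on a ball of radius $\rho$ and volume at least $v\rho^n$. Then $|\mathrm{Rm}|\le(\varepsilon\rho)^{-2}$ at its centre for $t\le(\varepsilon\rho)^2$, as long as the flow exists, where $\varepsilon=\varepsilon(n,v)>0$. Local initial bounds on derivatives of curvature then also persist, by Shi's local estimates with initial derivative bounds [MT, Chapter 3].

**(T2)** ([P, Proposition 11.4]). A complete nonflat ancient flow with bounded nonnegative curvature operator, noncollapsed at all scales, has asymptotic volume ratio zero.

## 2. The neckpinch

**Proposition 5.** *The flow of Theorem 1 has a Type I singularity at a time $T\le\frac12$, at which $\{0\}\times\Sigma$ shrinks to a point. We have $N^{\rm reg}=\{x\ne0\}$, and $g(T)$ is admissible with $\inf R>0$.*

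*Proof.* We adapt arguments of [AK1]. Write $g(t)=ds^2+\psi^2g_\Sigma$, where $s$ is arclength from $x=0$, and put $q=\psi_s$. Time derivatives are always taken at a fixed point of the manifold. The sectional curvatures are $-\psi_{ss}/\psi$ and $(1-q^2)/\psi^2$, and $R=6(1-q^2-\psi\psi_{ss})/\psi^2$.

Put $\mathcal P=\partial_t-\partial_s^2-(q/\psi)\partial_s$ and $\alpha=\psi\psi_{ss}+1-q^2$. Then
$$\psi_t=\psi_{ss}-\frac{2(1-q^2)}\psi,\qquad \mathcal Pq=\frac{2q(1-q^2)}{\psi^2},\qquad \alpha_t=\alpha_{ss}-\frac q\psi\alpha_s-\frac{8q^2}{\psi^2}\alpha .$$
Initially $q^2\le\frac14$ and $-\frac34\le\psi\psi_{ss}\le\frac14$, so $R\ge\frac13$ and $\alpha\ge0$. Both inequalities persist. Hence
$$|\psi\psi_{ss}|\le1-q^2,\qquad |\mathrm{Rm}|\le C\psi^{-2},\qquad -6\le(\psi^2)_t\le-2(1-q^2).$$

By reflection symmetry $q=0$ at $x=0,\pi$, and by the maximum principle $q>0$ in between. So $\psi$ is smallest at $x=0$. It follows that $T\le\frac12$, that $\psi(0,t)\to0$ as $t\nearrow T$, and that $\psi(0,t)^2\ge2(T-t)$. In particular the singularity is Type I.

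Since $\psi(x,t)^2\ge\psi(x,0)^2-3$, the flow is smooth up to time $T$ near $x=\pi/2$. By the strong maximum principle, $q(\pi/2,t)$ has a positive lower bound on $[0,T]$.

For $x\in[0,\pi]$,
$$s_t=3\int_0^s\frac{\psi_{ss}}\psi\,ds=\frac{3q}\psi+3\int_0^s\frac{q^2}{\psi^2}\,ds .$$
Using $\psi\psi_{ss}\le1$ in the first expression and $0\le q\le1$ in the second gives
$$s_t\le\frac{3s}{2(T-t)},\qquad 0\le s_t\le\frac3{\psi(0,t)}\le\frac3{\sqrt{2(T-t)}}. \tag{1}$$
Thus $s(\cdot,t)$ converges uniformly as $t\nearrow T$.

Choose $\varepsilon>0$ so that $q\ge\varepsilon T^{3/2}s$ on the parabolic boundary of $[0,\pi/2]\times[0,T)$. We have $\mathcal Pq\ge0$ and $\mathcal Ps\le s_t$. By (1), $(T-t)^{3/2}s$ is a subsolution of $\mathcal P$, so $q\ge\varepsilon(T-t)^{3/2}s$.

Fix $0<d<\sqrt T$. By (1), $s-3\sqrt2\,(d-\sqrt{T-t})$ is also a subsolution. Comparison starting at time $T-d^2$ gives
$$q\ge\varepsilon d^3(s-5d)\qquad\text{on }[0,\pi/2]\times[T-d^2,T).$$
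Integrating in $s$, with $d$ small, shows that $\psi(x,t)$ stays bounded below for each $x\ne0$. So $N^{\rm reg}=\{x\ne0\}$.

At time $T$ and for small $s$, take $d=s/10$. This gives $q\ge\varepsilon s^4/2000\ge\varepsilon\psi^4/2000$. The other end follows by reflection. ∎

## 3. Invariant metrics

### Fillings

Put $(\mathbf e_1,\mathbf e_2,\mathbf e_3)=(\mathbf i,\mathbf j,\mathbf k)$ and $G_i=\{e^{\varphi\mathbf e_i}\}\cdot Q_8$. The group $G_i$ acts orthogonally on the disc $D^2$, with boundary circle $G_i/Q_8$. The element $e^{\varphi\mathbf e_i}$ acts as the rotation by $4\varphi$. Therefore
$$D_i=S^3\times_{G_i}D^2$$
is a disc bundle over $S^3/G_i=\mathbb{RP}^2$ with boundary $\Sigma$. We call its zero section the *bolt*.

Let $M_{ij}=D_i\cup_\Sigma D_j$. Then $Y:=M_{11}=S^3\times_{G_1}S^2$ is an $S^2$-bundle over $\mathbb{RP}^2$, so $\pi_1(Y)=\mathbb Z_2$.

On the other hand, $M_{12}\cong S^4$. Indeed, $S^3$ acts through $SO(3)$ by conjugation on the unit sphere of traceless symmetric $3\times3$ matrices. The diagonal matrices with ordered entries form an arc meeting every orbit once. The isotropy group is $Q_8$ inside the arc, and it is two different groups $G_i$ at the endpoints.

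### Variables

Let $\omega_1,\omega_2,\omega_3$ be the left-invariant coframe dual to $\mathbf e_1,\mathbf e_2,\mathbf e_3$. The group $Q_8$ acts on $dx,\omega_1,\omega_2,\omega_3$ by four distinct characters. So every $S^3$-invariant metric is diagonal:
$$g=ds^2+f_1^2\omega_1^2+f_2^2\omega_2^2+f_3^2\omega_3^2 .$$
Ricci flow preserves invariance, and hence this form.

We work at an end filled by $D_1$, with $s$ the distance to the bolt. At the other end everything applies after permuting indices. Write
$$f_1=a,\qquad f_2=be^{\theta/2},\qquad f_3=be^{-\theta/2},$$
and define
$$Q=\frac ab,\qquad X=Q^2,\qquad p=a_s,\qquad u=\frac{bb_s}a,\qquad A=\frac{a_s}a=\frac pa,\qquad B=\frac{b_s}b=\frac{Xu}a,$$
$$c=\cosh\theta,\qquad \xi=\theta_s,\qquad \sigma=\frac{4\sinh\theta}a,\qquad E=b^2(\xi^2+\sigma^2).$$
The quantity $E$ measures the failure of local $U(2)$ symmetry. Note that
$$0\le c-1\le XE/32,\qquad b^2|\sigma\xi|\le E/2. \tag{2}$$

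Along a diameter of $D^2$, the $f_i$ are the lengths of the Killing fields generated by the $\mathbf e_i$. The first field vanishes at the centre and rotates the normal plane with speed $4$. The element $e^{\pi\mathbf i/4}$ reverses the diameter and exchanges the other two fields up to sign.

So for a smooth metric, $a$ and $\theta$ extend to smooth odd functions of $s$, and $b$ to a smooth positive even function. The functions $X,p,u,\xi,\sigma$ and $(4-p)/X$ are smooth and even, and
$$p=4,\qquad X=0,\qquad \xi=\sigma\qquad\text{at the bolt.}$$

### Evolution equations

Put $A_i=(\log f_i)_s$ and $S=\sum A_i^2=A^2+2B^2+\xi^2/2$. The Ricci eigenvalues of an orbit are
$$\nu_i=2\,\frac{f_i^4-(f_j^2-f_k^2)^2}{(f_1f_2f_3)^2},\qquad\{i,j,k\}=\{1,2,3\}.$$
Let $\Box=\partial_t-\partial_s^2-(A+2B)\partial_s$ be the heat operator. Ricci flow is the system
$$\Box\log f_i=-\nu_i,\qquad \partial_t(ds)=\big((A+2B)_s+S\big)\,ds. \tag{3}$$
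In our variables,
$$\Box\log a=-\frac{2X}{b^2}+\frac{\sigma^2}2,\qquad \Box\log b=\frac{2X-4c}{b^2},\qquad a^2\Box\theta=-8(2c-X)\sinh\theta. \tag{4}$$

By (3), $\Box(h_s)=(\Box h)_s-Sh_s$ for any invariant function $h$. Also $a\sigma_s=4c\xi-p\sigma$. Differentiating (4) therefore gives
$$\begin{aligned}
\Box A&=-SA-(4A-8B)X/b^2+\sigma(4c\xi-p\sigma)/a,\\
\Box B&=-SB+(4A-8B)X/b^2+8cB/b^2-X\sigma\xi/a,\\
a^2\Box\xi&=-(a^2S+16\cosh2\theta-8Xc)\,\xi+(8cp-4X^2u)\,\sigma .
\end{aligned}$$

Define
$$\mathcal L=\Box+2A\partial_s,\qquad \mathcal P=\Box+2(2B-A)\partial_s .$$
When the orbits are round, $\mathcal P$ is the operator of Section 2. Apply the identity
$$(\Box+2\phi_s\partial_s)(e^\phi h)=e^\phi\big(\Box h+(\Box\phi+\phi_s^2)h\big)$$
to $u=(b^2/a)B$, $p=aA$, $Xu=aB$ and $b\xi$. This yields
$$b^2\mathcal Pu=(4p-2Xu)(1-u^2)-\tfrac12uE-b^2\sigma\xi, \tag{5}$$
$$b^2\mathcal Lp=X(8Xu-6p-2pu^2)+4cb^2\sigma\xi-\tfrac12pE, \tag{6}$$
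$$b^2\mathcal L(Xu)=X(4p-10Xu-2Xu^3+8cu)+\tfrac12Xub^2(\sigma^2-\xi^2)-Xb^2\sigma\xi, \tag{7}$$
$$a^2(\Box+2B\partial_s)(b\xi)=-V\,b\xi+(8cp-4X^2u)\,b\sigma, \tag{8}$$
where
$$V=p^2+X^2u^2+\tfrac12a^2\xi^2+16\cosh2\theta-4Xc-2X^2 .$$

The chain rule applied to (4) gives
$$b^2\Box\log X=8(c-X)+b^2\sigma^2,\qquad a^2\Box Q=Q\big(4X(c-X)+\tfrac12a^2\sigma^2-(p-Xu)^2\big), \tag{9}$$
$$b^2\mathcal LX=X\big(8(c-X)+4pu-4Xu^2+b^2\sigma^2\big), \tag{10}$$
$$b^2\mathcal LQ=4Q(c-X)+p^2/Q-Q^3u^2+\tfrac12Qb^2\sigma^2, \tag{11}$$
$$b^2\mathcal P\log b=2X-4c+4Xu^2-2pu,\qquad \mathcal P(b^2)=4X-8c+4u(Xu-p). \tag{12}$$

At the bolt, $\mathcal P$ acts on smooth even functions as $\partial_t-4\partial_s^2$. So the bolt counts as an interior point in maximum principle arguments for $\mathcal P$. Since $(b^2)_{ss}=8u$ there, (12) gives
$$\partial_t(b^2)=16u-8\qquad\text{at the bolt.} \tag{13}$$

## 4. The approximating flows

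Let $g_0$ be admissible. Choose $x_0$ slightly before the first zero of $\psi'$, so that $\psi'>0$ on $(0,x_0]$ and $\psi'(x_0)<1$. Put $b_0=\psi(x_0)$, and fix $\kappa>0$ with
$$\psi'>\kappa\psi^4\ \text{ on }(0,x_0],\qquad \kappa(4b_0^2+1)^2<\tfrac12\psi'(x_0). \tag{14}$$
Define $U$ by $U(\psi(x))=\psi'(x)$. On this end, $g_0=U(b)^{-2}db^2+b^2g_\Sigma$.

### The caps

Fix a smooth convex nonincreasing function $\phi$ on $[0,\infty)$ with $\phi(y)=1-y$ near $0$ and $\phi=0$ for $y\ge2$. Put $\chi=1-e^{-3y}\phi$. Then $\chi(0)=0$, $\chi'(0)=4$, and $\chi=1$ on $[2,\infty)$. Moreover
$$3(1-\chi)\le\chi'\le4-3\chi,\qquad \chi''\le-3\chi'. \tag{15}$$

For small $r>0$ and $r\le b\le b_0$, set
$$y=\int_r^b\frac{2\,d\beta}{\beta U(\beta)},\qquad X=\chi(y),\qquad g_r=\frac{db^2}{XU^2}+b^2\big(X\omega_1^2+\omega_2^2+\omega_3^2\big).$$
Since $y\ge2\log(b/r)$, we have $g_r=g_0$ for $b\ge3r$. The modified region $\{y\le2\}$ has radial length $\int_0^2 b\,dy/(2\sqrt\chi)\le Cr$. Direct differentiation gives
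$$u=U(b),\qquad p=Xu+\chi'(y). \tag{16}$$

The function $b_s^2=XU^2$ is smooth in $b$ and has a simple zero at $b=r$. So $b$ is smooth and even in $s$, and $a=bb_s/U$ is smooth and odd with $a_s(0)=4$. Thus $g_r$ closes up smoothly on $D_1$.

Cap the other end in the same way with $D_1$ or $D_2$. This gives smooth invariant metrics $g_r$ on $M=Y$ or on $M=S^4$, as we choose.

Write a dot for $b\,\partial_b$. The scalar curvature of the cap satisfies
$$\begin{aligned}b^2R_{g_r}&=8-2X-2u\dot p-2(Xu^2)^{\displaystyle\cdot}-4pu-2Xu^2\\&=6X(1-u^2-u\dot u)+8(1-X)-12u\chi'-4\chi''.\end{aligned}$$
Here $6(1-u^2-u\dot u)=b^2R_{g_0}$. By (15), $R_{g_r}\ge XR_{g_0}+8(1-X)/b^2$. Hence, for small $r$,
$$R_{g_r}\ge\inf R_{g_0}. \tag{17}$$

### Control away from the caps

Let $g_r(t)$, $0\le t<T_r$, be the maximal Ricci flow starting from $g_r$. By (T1) we have:

> **(∗)** For each compact $Z\subset M^\circ$ there is $\tau_Z>0$ with the following property. For small $r$ and $t\in[0,\tau_Z]\cap[0,T_r)$, the metrics $g_r(t)$ on $Z$ are uniformly equivalent to $g_0$, and all their space and time derivatives are bounded independently of $r$.

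Let $\Omega\subset M$ be the compact region between the bolt and $\{x=x_0\}$. Let $Z_0$ be the region between $\{x=x_0/2\}$ and the corresponding orbit at the other end. We take $\tau\le\min(1,\tau_{Z_0},b_0^2/4)$, to be decreased independently of $r$, and put $I_r=[0,\tau]\cap[0,T_r)$.

Initially $\theta$ vanishes near $x_0$, and by (4) so does $\theta_t$. So for small $\tau$, (∗) gives the following at $x=x_0$, for $t\in I_r$:
$$\tfrac12b_0\le b\le2b_0,\qquad \tfrac12\psi'(x_0)<u<1,\qquad |\theta|/Q+b|\xi|\le C_0t^2. \tag{18}$$
The constant $C_0$ does not depend on $r$ or $\tau$.

## 5. Preserved inequalities

Below, $O(E)$ denotes a quantity bounded by a numerical constant times $E$. We fix a numerical constant $\delta\in(0,\frac1{48}]$ that is small compared with the reciprocals of these constants.

**Proposition 6.** *There is $\tau>0$ such that, for all small $r$, the following hold on $\Omega\times I_r$:*

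* **(I1)** $X<1.01$;
* **(I2)** $\kappa(b^2+t)^2<u<1.01$;
* **(I3)** $(4-p)/X>\frac65$;
* **(I4)** $p>3(1-Q)$;
* **(I5)** $p>\frac23Xu$.

*Moreover $u\le1$, $|\theta|\le1$ and $E\le\delta u$.*

*Proof.* At $t=0$ we have $X\le1$ and $u\le1$, and (15) and (16) give
$$Xu+3(1-X)\le p\le4-2X .$$
Together with (14), this shows that (I1)–(I5) hold initially.

At $x=x_0$ we initially have $X=1$ and $p=u\in(0,1)$. So by (∗), for small $\tau$, the inequalities (I1)–(I5) and $p+\frac54X<4$ hold at $x_0$ throughout $I_r$.

The conditions (I1)–(I5) are open. Suppose one of them first fails at a time $t^*\in I_r$. On $\Omega\times[0,t^*]$ their non-strict versions hold. They imply
$$0<\tfrac13u\le p\le4,\qquad 4p-2Xu\ge p,\qquad b\le2b_0. \tag{19}$$
For $p\ge u/3$, use (I4) if $Q\le\frac34$ and (I5) otherwise. The bound on $b$ holds because $b_s=Qu\ge0$.

**Step 1: $E$ is small.** Fix $t'\in(0,t^*]$ and put $\eta=C_0t'^2$. We may assume $\eta\le\frac12$. We claim that $|\theta|\le\eta Q$ on $\Omega\times[0,t']$.

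This holds at $t=0$, at the bolt, and at $x_0$. By (I1)–(I3), $|p-Xu|\le4-\frac65X$. So at a positive maximum of $\pm\theta-\eta Q$, equations (4) and (9) would give
$$\begin{aligned}0\le a^2\Box(\pm\theta-\eta Q)&\le-\eta Q\big[16-8X+4X(1-X)-(4-\tfrac65X)^2\big]\\&=-\eta QX(5.6-5.44X)<0 .\end{aligned}$$
This proves the claim. It follows that $|\theta|\le1$ and $|b\sigma|=4|\sinh\theta|/Q\le8\eta$.

In (8) we have $V\ge p^2+9c^2$, and hence $|8cp-4X^2u|\le2V$. At the bolt $b\xi=b\sigma$. The maximum principle therefore gives $|b\xi|\le16\eta$.

Since $t'$ was arbitrary, $E\le320C_0^2t^4$. Also $u\ge\kappa t^2$. If we choose $\tau$ with $320C_0^2\tau^2\le\delta\kappa$, then
$$E\le\delta u\qquad\text{on }\Omega\times[0,t^*].$$

**Step 2: $u\le1$.** Where $u>1$, (2), (5) and (19) give $\mathcal Pu<0$. Since $u\le1$ initially and at $x_0$, it follows that $u\le1$ everywhere.

**Step 3: (I1) is strict.** At a maximum with $X=1.01$, (2) and (9) would give $0\le b^2\Box\log X\le-0.08+2E<0$.

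**Step 4: the lower bound in (I2) is strict.** By (5) and (19),
$$b^2\mathcal Pu\ge\tfrac7{48}u-E\ge\tfrac18u\qquad\text{wherever }u\le\tfrac34. \tag{20}$$
By (12) and (I5), $\mathcal P(b^2)\le4X-8+\frac43X<-1$. Hence $\mathcal P\big((b^2+t)^2\big)\le0$.

At a first zero of $u-\kappa(b^2+t)^2$ we have $u\le\frac12$, by (14). So $\mathcal P\big(u-\kappa(b^2+t)^2\big)>0$ there, which is impossible.

**Step 5: (I3) is strict.** We show that $p+\frac54X\le4$. This holds initially, at $x_0$, and at the bolt. By (6) and (10),
$$\begin{aligned}b^2\mathcal L(p+\tfrac54X)={}&X\big[p(5u-6-2u^2)+X(8u-5u^2)+10(1-X)+O(E)\big]\\&+4cb^2\sigma\xi-\tfrac12pE .\end{aligned}$$
For $0\le u\le1$ we have $5u-6-2u^2\le-3$ and $8u-5u^2\le4$.

Consider a point where $p>4-\frac54X$. There the bracket is at most $-2+O(E)$. By (2), the last two terms are together at most $\frac12(4c-p)E\le XE$. So $\mathcal L(p+\frac54X)<0$ at such a point, and the maximum principle gives the claim. Hence $(4-p)/X\ge\frac54$, including at the bolt by continuity.

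**Step 6: (I4) is strict.** Suppose $p=3(1-Q)$ at some point at time $t^*$. This point is not on the bolt, and $Q<1$ there by (19). Thus
$$12Q(1-X)=4Q(1+Q)p\ge8Xp\ge X(6+2u^2)p .$$
Equations (6) and (11) now give
$$b^2\mathcal L(p+3Q)\ge Q^3u(8Q-3)+3p^2/Q+O(E).$$
If $Q\ge\frac12$, the first term is at least $u/8$. If $Q<\frac12$, then $p>\frac32$, and the first two terms sum to more than $1$. In both cases $\mathcal L(p+3Q)>0$, which is impossible at a first touching point.

**Step 7: (I5) is strict.** Suppose $p=\frac23Xu$ at some point at time $t^*$. Again this point is not on the bolt. By (I4), $3(1-Q)\le\frac23Q^2$, which forces $X>\frac23$. By (6) and (7), at this point
$$b^2\mathcal L(p-\tfrac23Xu)=\tfrac{16}9Xu(5X-3)+O(E)\ge\tfrac13u+O(E)>0 .$$
This is impossible.

So (I1)–(I5) all hold at $t^*$, a contradiction. They therefore hold throughout $I_r$, and so do the conclusions of Steps 1 and 2, together with (19) and (20). ∎

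## 6. Proof of Theorems 4 and 1

### The bolt grows to a definite size

Fix $t_1\in(0,\tau)$. For $t>t_1$ put
$$\gamma=\frac{\kappa t_1^2}{200},\qquad F=\Big(\frac{b^2}{t-t_1}\Big)^\gamma .$$
By (12), $b^2\mathcal P\log b\ge-13$. So wherever $F\le1$,
$$b^2\mathcal PF=\gamma F\Big(2b^2\mathcal P\log b-\frac{b^2}{t-t_1}-4\gamma Xu^2\Big)\ge-32\gamma F. \tag{21}$$

**Lemma 7.** *On $\Omega$ we have $b^2\ge6^{-1/\gamma}(t-t_1)$ for all $t\in I_r$ with $t>t_1$.*

*Proof.* The function $u-\frac34(1-F)$ is positive wherever $F\ge1$. In particular it is positive at $x_0$, and everywhere for $t$ close to $t_1$. At a first zero we would have $F<1$ and $u<\frac34$. Then (20) and (21) would give
$$b^2\mathcal P(u+\tfrac34F)\ge\tfrac18\kappa t_1^2-24\gamma>0,$$
which is impossible. Hence $u>\frac34(1-F)$.

By (13), $\partial_t(b^2)\ge4-12F$ at the bolt. This is at least $2$ whenever $b^2\le6^{-1/\gamma}(t-t_1)$. So the claimed bound holds at the bolt. It holds on all of $\Omega$ because $b_s\ge0$. ∎

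### Curvature

**Lemma 8.** *For each $t_1\in(0,\tau/2)$ there is a constant $C$, independent of $r$, such that $(t-2t_1)|\mathrm{Rm}|\le C$ on $M$ for all $t\in I_r$ with $t\ge2t_1$.*

*Proof.* We first establish two facts on $\Omega$, for $t\ge2t_1$.

*Volume.* By (∗), the distance between the orbits $\{x=x_0/2\}$ and $\{x=x_0\}$ is at least some fixed $2\rho_0>0$. Let $z\in\Omega$ have distance at least $\rho_0$ from $\{x=x_0\}$, and let $\rho\le\rho_0$.

The ball of radius $\rho$ about $z$ contains an intrinsic ball of radius $\rho/2$ in each orbit with $s-s(z)\in[\rho/4,\rho/2]$. Since $a_s\ge\kappa t_1^2/3$, these orbits satisfy $2b\ge a\ge\kappa t_1^2\rho/12$.

As $|\theta|\le1$, the metric of such an orbit is uniformly equivalent to $a^2\omega_1^2+b^2(\omega_2^2+\omega_3^2)$. On the double cover $S^3/\langle\mathbf i\rangle$, the latter metric is a Riemannian submersion over a round sphere of radius $b/2$, with fibres of length $\pi a/2$. So the intrinsic balls have volume at least a constant times $\rho^3$. Integrating in $s$ gives
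$$\operatorname{vol}\mathbb B(z,\rho)\ge v\rho^4,\qquad v=v(t_1)>0. \tag{22}$$

*Curvature components.* We use the orthonormal frame dual to $ds,f_i\omega_i$, which is parallel along radial geodesics. Let $K_i=-(A_i)_s-A_i^2$ be the radial sectional curvatures. We claim that
$$\text{every curvature component other than }K_1,K_2,K_3\text{ is bounded by }C/(ab). \tag{23}$$

By Proposition 6 and (4), we have $|A_1|\le4/a$, $|A_2|+|A_3|\le C/b$ and $|\nu_i|\le C/(ab)$. The Gauss equation then bounds the tangential components.

By the Codazzi equation, the components with one radial index are linear combinations of the quantities $\mu_i(A_j-A_k)$, with $i,j,k$ distinct. Here
$$\mu_i=\frac{f_j^2+f_k^2-f_i^2}{f_1f_2f_3}$$
are the connection coefficients of the orbit. Explicitly, $\mu_1=(2c-X)/a$ and $\mu_{2,3}=Q/b\mp\sigma/2$. So these components are also bounded by $C/(ab)$. The remaining components vanish by symmetry, and (23) follows.

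*Blow-up.* Suppose the lemma fails. Then there are $r_j$, not necessarily distinct, and points $(z_j,t'_j)$ that maximize $(t-2t_1)|\mathrm{Rm}|$ over $M\times[2t_1,t'_j]$, with maximum tending to infinity.

Rescale parabolically at $(z_j,t'_j)$ by $\Lambda_j=|\mathrm{Rm}|(z_j,t'_j)\to\infty$. The rescaled flows have $|\mathrm{Rm}|\le2$ on time intervals exhausting $(-\infty,0]$. By Shi's estimates, $|\nabla\mathrm{Rm}|\le C$ on compact time intervals.

By (∗), $z_j\notin Z_0$ for large $j$, so we may assume $z_j\in\Omega\setminus Z_0$. By (22) and Hamilton's compactness theorem, a subsequence converges to a complete nonflat ancient flow of bounded curvature. In the limit, (22) holds for all balls.

We show that the limit has nonnegative curvature operator. Work in the rescaled metrics, at a fixed time and at bounded distance from $z_j$. By Lemma 7, $b\to\infty$ uniformly, so $A_2,A_3\to0$. Hence the integrals of $K_2$ and $K_3$ over bounded radial intervals tend to zero. Since their radial derivatives are bounded, $K_2,K_3\to0$.

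At distance at least $\rho>0$ from the bolt we have $a\ge\kappa t_1^2\rho/3$. So by (23), all components except $K_1$ tend to zero there. In particular $K_1=R/2+o(1)$. Before rescaling $R\ge-2/t$, so $K_1\ge-o(1)$.

Since $\rho$ is arbitrary and $|\nabla\mathrm{Rm}|\le C$, the limit has nonnegative curvature operator everywhere. This contradicts (T2). ∎

If $T_r\le\tau$ for some small $r$, then Lemma 8 with $t_1=T_r/4$ would bound the curvature up to the maximal time. This is impossible, so $T_r>\tau$.

### Distances

Integrate (3) from the bolt, using $p_s/a=((p-4)/a)_s-p(4-p)/a^2$. With $w=Xu$, this gives
$$s_t=\frac{p-4+2w}a+\int_0^s\frac{2w^2+\frac12Xb^2\xi^2-p(4-p)}{a^2}\,ds .$$
Proposition 6 gives $\frac23w\le p\le4-\frac23w$ and $w\le1.01$. Hence
$$p(4-p)-2w^2\ge w\big(\tfrac83-\tfrac{22}9w\big)\ge\tfrac16w\ge\tfrac12XE .$$
So the integrand is nonpositive, and
$$s_t\le2w/a\le3/b. \tag{24}$$
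Each orbit in $\Omega$ has intrinsic diameter at most $Cb$. Applying (24) at $x_0$ therefore shows that the diameters of $(M,g_r(t))$ are uniformly bounded.

Now fix a small $x>0$ and let $Z_x=[x,\ell-x]\times\Sigma$. By (∗) and (24), for all sufficiently small $r$ and $t$, depending on $x$,
$$b(x,t)\le2\psi(x)\le2x,\qquad s(x,t)\le x+Cr+6t/\psi(x)\le2x .$$
Thus both components of $M\setminus Z_x$, and their boundaries, have intrinsic diameter at most $Cx$. The same is true in the completion $\overline{M^\circ}$ of $(M^\circ,g_0)$. On $Z_x$ we have $g_r(t)\to g_0$ as $t\to0$, uniformly in $r$. Since $x$ is arbitrary,
$$\lim_{t\to0}\ \limsup_{r\to0}\ d_{GH}\big((M,g_r(t)),\overline{M^\circ}\big)=0. \tag{25}$$

### The limit

We have curvature bounds for $t>0$ from Lemma 8, a diameter bound, and noncollapsing at $x_0$ from (∗). By Hamilton's compactness theorem, there are a sequence $r\to0$ and diffeomorphisms $\Phi_r$ of $M$ such that $\Phi_r^*g_r(t)$ converges smoothly to a Ricci flow $g(t)$ on $M\times(0,\tau]$.

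By (∗), Lemma 8 and Shi's estimates, we may also assume that $g_r(t)$ converges in $C^\infty_{\rm loc}(M^\circ\times[0,\tau])$ to a flow $g^\circ(t)$ with $g^\circ(0)=g_0$.

On compact subsets of $M^\circ$, the maps $\Phi_r^{-1}$ are isometric embeddings between smoothly convergent metrics. A subsequence therefore converges to a map $\iota:M^\circ\to M$ with $\iota^*g(t)=g^\circ(t)$. It is injective, because distinct points of $M^\circ$ stay a definite $g_r(\tau)$-distance apart.

Gromov–Hausdorff convergence follows from (25). The scalar curvature bound follows from (17) and the maximum principle. This proves Theorem 4. Applying it to the metric $g(T)$ of Proposition 5 proves Theorem 1. ∎

## 7. Many continuations

### Proof of Corollary 2

Lift the flow of Theorem 1 to $(\mathbb R/2\pi m\mathbb Z)\times\Sigma$, and take the product with a flat torus $\mathbb T^{n-4}$. At time $T$ the regular set has $m$ components. Each can be continued independently, on $S^4\times\mathbb T^{n-4}$ or on $Y\times\mathbb T^{n-4}$. The number of components whose fundamental group has torsion can thus be any of $0,\dots,m$. This proves (1).

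For (2), lift to $\mathbb R\times\Sigma$ instead. There is a continuation for every sequence in $\{S^4,Y\}^{\mathbb Z}$. An isometry between two of the resulting spacetimes permutes the necks and preserves their adjacency. So the two sequences differ by a shift or a reflection, and each isometry class contains only countably many sequences. ∎

### Proof of Theorem 3

Lift $g_0=g(T)$ to $(0,\ell)\times S^3$, and shift time so that $T=0$. We repeat the construction with round caps.

**The caps.** Let $\zeta$ be a smooth nondecreasing function with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[3,\infty)$. At each end put
$$g_r=U_r^{-2}db^2+b^2g_{S^3},\qquad 1-U_r^2=\zeta(b/r)(1-U^2).$$
Then $U\le U_r\le1$, and $g_r$ is a smooth rotationally symmetric metric on $S^4$. Since $b^2R_{g_r}=(6+3b\partial_b)(1-U_r^2)$, we have $R_{g_r}\ge\zeta R_{g_0}\ge0$. Statements (∗) and (18) hold as before.

**Slope estimates.** Now $X=1$, $\theta=0$ and $p=u=b_s$, with $u=1$ at the pole. Equations (5) and (12) become
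$$b^2\mathcal Pu=2u(1-u^2),\qquad \mathcal P(b^2)=-4 .$$
Hence $|b_s|\le1$ on $S^4$. As in Step 4, $u>\kappa(b^2+t)^2$ on $\Omega$. So (21) holds away from the pole.

We claim that $1-u\le F$ on $\Omega$ for $t>t_1$. This holds at the pole and at $x_0$. The positive part of $1-u-F$ tends to zero uniformly as $t\searrow t_1$. At a positive maximum of $1-u-F$ we would have
$$0\ge b^2\mathcal P(u+F)\ge(1-u)(2u-32\gamma)>0 .$$
This proves the claim.

**Curvature.** The sectional curvatures are
$$L=\frac{1-u^2}{b^2},\qquad K=\Big(\frac{1-u}b\Big)_s+\frac{u(1-u)}{b^2}. \tag{26}$$
Suppose the conclusion of Lemma 8 fails, and rescale as in its proof. Since $|\nabla\mathrm{Rm}|\le C$, we have $|\mathrm{Rm}|\ge\frac12$ on a radial interval $J$ near $z_j$, of fixed length $\rho>0$ and at distance at least $\rho$ from the pole.

On $J$, the rescaled radius $\hat b=\Lambda_j^{1/2}b$ is at least $\kappa t_1^2\rho$. By the claim,
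$$(1-u)/\hat b\le C\Lambda_j^{-\gamma}\,\hat b^{2\gamma-1}\to0 .$$
By (26), $L\to0$ on $J$, and the integrals of $K$ over subintervals of $J$ tend to zero. The derivative bound then gives $K\to0$ on $J$, a contradiction. So Lemma 8 holds for these flows too.

**The limit.** By (26), $s_t=-3\int_0^sK\,ds\le0$ on $\Omega$. Thus $b\le s(x,t)\le x$ for all $t\le\tau$.

As in Section 6, we obtain a smooth limit flow on $S^4\times(0,\tau]$ with $R\ge0$. It attains $g_0$ locally smoothly and in the Gromov–Hausdorff sense. Because $s(x,t)\le x$, the image of $\iota$ omits exactly two points.

The rotational symmetry extends to these two points. Dividing by $Q_8$ gives the required orbifold flow on $S^4/Q_8$.

**Delayed resolution.** For each $t_*\in(0,\tau)$, the regular part of the orbifold at time $t_*$ is admissible. Indeed, it has finite length, $|b_s|\le1$, $b\to0$ at both ends, and $|b_s|\ge\kappa t_*^2$ near them. Theorem 4 continues it smoothly on $S^4$, with $R\ge0$, for $t_*<t\le t_*+\tau(t_*)$.

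Uncountably many of the intervals $(t_*,t_*+\tau(t_*))$ contain one and the same rational number. Stop the corresponding evolutions at that time. Their spacetimes are pairwise non-isometric, because $t_*$ is the last time at which the regular part of the time slice is noncompact. ∎
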